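\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\st}{{\mathsf e}}
\newcommand{\Ex}{{\mathsf E}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Sublimation and percolation in the three-dimensional Lennard-Jones gas with a steep well}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that classical particles in $\R^3$ with the pair potential $r^{-2n}-2r^{-n}$, $n$ large, have a first-order phase transition at every sufficiently low temperature. At the transition a dilute gas without infinite clusters coexists with a percolating crystal, which breaks the translation and rotation symmetries. The same holds for steep Morse potentials, and for every rapidly decaying radial potential whose ground state satisfies a Peierls-type condition.

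The proof of the transition is a renormalization argument on random isotropic nets. It allows all defects, including dislocations, grain boundaries and voids. The ground state condition is derived from Hales' theorem on packings with kissing number twelve.
\end{abstract}

\section{Introduction}

It is an old problem to prove a phase transition for identical classical particles with a pair potential of Lennard-Jones type \cite{Si,LMP}. Pechersky and Yambartsev \cite{PY} start from this problem and study a substitute for it, the appearance of an infinite cluster. They find a region of percolation and a region of non-percolation in the plane of the Poisson rate $\lambda$ and the inverse temperature $\beta$. Jansen \cite{Ja} obtained sharper bounds at low temperature. Neither result produces a singularity of the pressure or two Gibbs measures.

The known continuum transitions use special features of the interaction. Ruelle \cite{Ru71} uses a symmetry between two species, and Johansson \cite{Jo} a slowly decaying attraction on the line. Lebowitz, Mazel and Presutti \cite{LMP} treat a Kac interaction with a four-body term. He, Jauslin, Lebowitz and Peled \cite{HJLP} treat a Kac pair potential adapted to a partition of space into cubes. Dereudre and Renaud-Chan \cite{DR} treat saturated interactions. The preprints \cite{OA} construct special radial pair potentials with long tails whose free energy is singular.

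For a single short-range well the dense phase at low temperature should be a crystal. Crystallization at zero temperature was proved by Theil \cite{Th} in the plane, and by Flatley and Theil \cite{FT} in space with a three-body term; see the survey \cite{BL}. At positive temperature, order has been proved in models where a crystalline structure is part of the definition \cite{HMR,Au,BCH,GT}.

Here we treat the unrestricted particle system. For $\varphi(r)=r^{-2n}-2r^{-n}$ with $n$ large and fixed, the result is as follows.

\medskip
\textit{For every large $\beta$ there is a rate $\lambda_*(\beta)$ at which the density jumps from almost zero to almost the density of the ground state.}

\medskip
\textit{At this rate there are a gas state, in which all clusters are finite, and a crystal state, which has Bragg peaks and an infinite cluster.}

\medskip
The potential has no cutoff, no hard core and no Kac parameter. We obtain no explicit bound on $n$, and the classical exponent $n=6$ is not covered.

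The difficulty is that a crystal has massless elastic modes and can change its orientation by means of dislocations. The contour method of Pirogov and Sinai \cite{PS} therefore does not apply directly. We use a block spin transformation with small and large fields, in the tradition of Gaw\c edzki and Kupiainen \cite{GK} and Balaban \cite{Ba}, with polymer norms as in Brydges and Yau \cite{BY}. A fixed grid of blocks would act on the crystal as an external field, because the broken symmetries are motions of space itself. We therefore place the block spins on random isotropic nets and integrate over the nets. Random lattices were proposed for a similar purpose in field theory \cite{CFL}.

Section \ref{Mod} gives the definitions and the results, and Section \ref{pro} the proofs.

\section{Model and Results}\label{Mod}

\subsubsection*{The Hamiltonian and the Gibbs measures}

A configuration $\omega$ is a locally finite subset of $\R^3$ or of a cubic torus $\T$. The potential $\varphi:(0,\infty)\to\R\cup\{\infty\}$ is bounded below, and
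\[
H(\omega)=\sum_{\{x,y\}\subset\omega}\varphi(|x-y|),\qquad
Z_\T=\sum_{j\ge0}\frac{\lambda^j}{j!}\int_{\T^j}e^{-\beta H}.
\]
Our potentials are superstable and regular in the sense of \cite{Ru70}. So $\lim|\T|^{-1}\log Z_\T$ exists and is convex in $\log\lambda$. Its left and right derivatives in $\log\lambda$ are the densities $\rho^-(\lambda)\le\rho^+(\lambda)$.

Gibbs measures are the tempered solutions of the DLR equations. We use the variational principle \cite{Ge} in the following form. If translation invariant laws on growing tori have relative entropy $o(|\T|)$ with respect to the Gibbs distributions, then a subsequence converges locally to a translation invariant Gibbs measure.

\subsubsection*{The percolation}

Join two particles when their distance is at most $\ell$. The connected components are the $\ell$-\textit{clusters}.

\subsubsection*{The ground state condition}

Let $\X\subset\R^3$ be a periodic set with a centre of symmetry. Let $\rho_0$ be its density, and $\ell_0$ the least $\ell$ for which it is one cluster. A \textit{version} of $\X$ is its image under a linear map near the identity which commutes with the point group.

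Fix $r_0$ smaller than the minimal distance in $\X$. Fix $R_0$ so large that two isometric copies of $\X$ which nearly agree in a ball of radius $R_0/2$ differ by a small motion. Fix a smooth cutoff $\chi_0$ with values in $[0,1]$, equal to $1$ on $[0,\frac12]$ and to $0$ beyond $1$. Let $H^R$ be the Hamiltonian with potential $\varphi(r)\chi_0(r/R)$.

Given a version $\X_R$ and $x\in\omega$, let $m_x$ be the number of other particles within distance $r_0$ of $x$. Let $d_x$ be the infimum of those $\delta$ for which $\omega$ and some isometric copy of $\X_R$ have a partial matching that moves points by at most $\delta$ and covers both sets in $B(x,R_0)$. For a displacement field $u$ on $\X_R$, let $[u]_y$ be its distance from the infinitesimal rigid motions on $B(y,R_0)$.

\medskip\noindent
\textbf{Condition $P(\alpha,\kappa)$.} We have $|\varphi(r)|\le Cr^{-\alpha}$ for large $r$. For every large $R$ there are a version $\X_R$, tending to $\X$ as $R\to\infty$, a number $e_R$, and a decomposition
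\[
H^R(\omega)-e_R\#\omega=\sum_{x\in\omega}H_x(\omega)
\]
valid on all large tori. The function $H_x$ is invariant under isometries and depends only on $\omega\cap B(x,CR)$. With constants independent of $R$, the following hold.
\begin{itemize}
\item[(P1)] $H_x\ge c\,(\min(1,d_x^2)+m_x)$.
\item[(P2)] If in $B(x,CR)$ the configuration is $\X_R$ displaced by $u$, and $\|u\|_\infty\le R^{-\kappa}$, then $|H_x-Q_x(u)|\le R^\kappa\|u\|_\infty^3$. Here $Q_x$ is a quadratic form with $Q_x(u)\le C\sum_y(1+|x-y|)^{-10}[u]_y^2$.
\end{itemize}
Thus $\X$ is the ground state, small deformations cost quadratically, and every defect costs a fixed amount. The ground state energy per particle is $e_0=e_R+O(R^{3-\alpha})$.

\subsubsection*{The main result on the phase transition}

\begin{theorem}\label{main}
For every $\kappa$ there is $\alpha_0$ with the following property. Let $\varphi$ satisfy $P(\alpha,\kappa)$ with $\alpha\ge\alpha_0$, and let $\ell>\ell_0$. For every sufficiently large $\beta$ there is a rate $\lambda_*=\beta^{3/2}e^{\beta e_0+O(1)}$, with two translation invariant Gibbs measures $P^{g}$ and $P^{c}$, such that:
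\begin{enumerate}
\item $\rho^-(\lambda_*)\to0$ and $\rho^+(\lambda_*)\to\rho_0$ as $\beta\to\infty$. The densities of $P^g$ and $P^c$ tend to $0$ and $\rho_0$.
\item For some $\mathbf k\ne0$ and $c>0$,
\begin{equation}\label{bragg}
\int\Big|\sum_{x\in\omega\cap B(0,r)}e^{i\mathbf k\cdot x}\Big|\,dP^c\ge cr^3\qquad\text{for all }r\ge1 .
\end{equation}
The measure $P^c$ is not rotation invariant, and there are Gibbs measures which are not translation invariant.
\item Under $P^g$ all $\ell$-clusters are almost surely finite. Under $P^c$ the probability that an infinite $\ell$-cluster meets $B(0,R_0)$ tends to $1$ as $\beta\to\infty$.
\end{enumerate}
\end{theorem}

\subsubsection*{The main result on the ground state}

\begin{theorem}\label{ground}
Let $\varphi=w^2-2w$, where $w(r)=r^{-n}$ or $w(r)=e^{-n(r-1)}$. There is an absolute $\kappa$ such that $P(n,\kappa)$ holds for all large $n$, with $\X$ a slightly strained hexagonal close packing.
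\end{theorem}

\begin{corollary}
For all sufficiently large $n$, the conclusions of Theorem \ref{main} hold for the Lennard-Jones potential $r^{-2n}-2r^{-n}$ and for the Morse potential $e^{-2n(r-1)}-2e^{-n(r-1)}$.
\end{corollary}

\section{Proofs}\label{pro}

\subsection{The proof of the phase transition}

At each of a sequence of scales we record, at the points of a random net, whether the system looks empty or looks like a crystal, and which crystal. We show that the weight of these records keeps its form from one scale to the next. It is the weight of linear elasticity, with corrections that decrease and with a penalty for defects that increases. Only one parameter grows, the difference of the free energies of the two phases. It is fixed by the choice of $\lambda$.

\subsubsection*{The scales and the nets}

We choose a small $a>0$ and then large numbers $\sigma,T,E,N,\alpha_0$, each in terms of $\kappa$ and the preceding ones. Finally $\beta$ is large. Constants $c,C$ do not depend on $\beta$, on the scale or on the torus. When $C$ is an exponent it is an absolute number. Put
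\[
M_k=2^k\beta^{1/N^2},\qquad L_0=M_0^N,\qquad L_{k+1}=M_kL_k ,
\]
so that $L_k\ge M_k^N$. At level $k$ we drop the index, measure lengths in units of $L$, and set
\[
D=(\log M)^3,\qquad \nu=e^{\sqrt{\log M}},\qquad\tau=M^T,\qquad\epsilon=M^{-E}.
\]
Every power of $D$ is $o(\nu)$, and every power of $\nu$ is $M^{o(1)}$. Primes refer to level $k+1$.

An error is \textit{negligible} if it is $O(\epsilon^3)$. The errors so described carry a factor such as $e^{-c\log^2M}$ or $L^{-1/2}$, or $\beta^{-1/3}$ in the first step. They remain negligible after multiplication by the powers of $M$ and $\tau$ that occur.

A \textit{net} of mesh $1$ is built from independent Poisson processes $\Pi_1,\Pi_2,\dots$ of rate $1$. A point of $\Pi_t$ is \textit{lonely} if no other point of $\Pi_t$ is within distance $100$. In round $t$ we accept each lonely $x$ for which $B(x,1)$ contains a point farther than $2$ from all previously accepted points. We give $x$ the least colour not yet used within distance $100$.

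Once a ball of radius $\frac12$ has received a lonely point, all of it is within distance $2$ of the net. Hence the net is $1$-separated and $2$-dense, and has boundedly many colours. Its law in $\R^3$ is invariant under isometries.

A set is \textit{finished} at time $t$ if each ball of radius $\frac12$ meeting its $1$-neighbourhood has by then received a lonely point. For a set of diameter $r\ge1$ this fails with probability at most $Cr^3e^{-ct}$. No point is accepted later in a finished set. The first $t$ rounds have range of dependence $Ct$.

Each level has two nets, independent of each other and of the other levels. The points of the first, of mesh $1$, are the \textit{nodes}. The coloured Voronoi cells of the second, of mesh $D$, are the \textit{cells}. Two cells are neighbours if their centres are within distance $10D$.

\subsubsection*{The marks}

Level $k$ has a version $\X_k$ of $\X$ and a positive definite quadratic form $\C_k$ on symmetric matrices, invariant under the point group. A \textit{frame} is an isometric copy of $\X_k$, together with the rotated form $\C$.

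Each node $x$ carries a \textit{mark} $X_x$. It is $\varnothing$, or $*$, or a \textit{crystal}, by which we mean an image of $\X$ under an affine map with linear part in a small fixed neighbourhood of $O(3)$. If $P$ is a crystal and $X_x=(\mathrm{id}+u)P$ with $u$ affine, the \textit{coordinates} of $X_x$ relative to $P$ are, in the original units of length,
\[
u_x=(\beta L)^{1/2}\big(u(x),L\nabla u\big)\in\R^{12}.
\]
We use coordinates only when they are at most $\tau^2$, and then they are unique. Composition of maps adds coordinates, up to an error negligible in $C^1$. In particular a change of frame adds an infinitesimal rigid motion.

On crystals we use the Haar measure of the affine group, normalized to be $(2\pi)^{-6}du_x$ at a frame. The marks $\varnothing$ and $*$ have mass $1$. The total mass is at most $(\beta L)^C\le e^D$.

Put $\E_x=0$ if all marks within distance $10$ of $x$ are $\varnothing$. Otherwise let $\E_x$ be the infimum over frames of $\sum_{|y-x|\le10}|u_y|^2$; it is $\infty$ if these coordinates exist in no frame. The node is \textit{bad} if $\E_x>\tau$, and \textit{good} otherwise. Let $\cR$ be the $D^2$-neighbourhood of the bad nodes. Near a point outside $\cR$ the marks are all empty or all crystals.

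\subsubsection*{The linear theory}

Fix a frame. For a vector field $\theta$ let $\st\theta$ be its symmetric gradient, and let $A$ be the operator of the form $\int\C(\st\theta,\st\theta)$. Let $\psi$ be a smooth radial probability density supported in $B(0,\frac14)$, and $\psi_M=M^{-3}\psi(\cdot/M)$. Let $J_x\theta\in\R^{12}$ be the value and gradient at $x$ of the best affine approximation of $\theta$ in $L^2(\psi(\cdot-x))$. Let $J'_y$ be the same functional in the units of level $k+1$. It uses $\psi_M$, and multiplies the value by $M^{1/2}$ and the gradient by $M^{3/2}$.

For data $u=(u_x)$ at the nodes, let $\theta^u$ minimize the integral of
\[
\tfrac12\C(\st\theta,\st\theta)(z)+\tfrac12\sum_x\psi(z-x)|J_x\theta-u_x|^2 ,
\]
and let $q(z)$ be this density at $\theta^u$. By Korn's inequality
\begin{equation}\label{qE}
\int_{B(x,11)}q\ge c\,\E_x-1 .
\end{equation}

For a measure $\mm$ of \textit{springs} put $G_\mm=(A+\int J_x^*J_x\,\mm(dx))^{-1}$. We allow springs of both levels, using $J'$ for those of level $k+1$. They are placed at nodes or spread by Lebesgue measure, with bounded weights. Write $G$ and $G'$ when the springs are the nodes of level $k$ and of level $k+1$ respectively.

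Korn's inequality gives $G^{-1}\ge c(1-\nabla^2)$, and $G_\mm^{-1}\ge c(M^{-2}-\nabla^2)$ for every $\mm$ used below. Conjugation by $e^f$ changes these forms by a small fraction if $|\nabla f|\le c$, respectively $|\nabla f|\le c/M$. So the inverses decay exponentially, with length $1$, respectively $M$. Interior elliptic estimates give the corresponding pointwise bounds.

Define the signed measure
\[
\Delta(\mm_0,\mm_1)(dx)=\tfrac12\int_0^1\tr\big(J_xG_{(1-s)\mm_0+s\mm_1}J_x^*\big)\,ds\;(\mm_1-\mm_0)(dx).
\]
It is a local form of $\frac12\log\det(G_{\mm_0}G_{\mm_1}^{-1})$. Let $\Delta(z)$ be the convolution of $\psi$ with $\Delta(\text{Lebesgue},\text{nodes})$. It is bounded.

We evaluate quantities of the linear theory on actual marks by the following convention. At a point $z$ we use the frame given by the polar decomposition of the nearest mark. We keep the data and springs within $\log^2M$ decay lengths of $z$, and use zero data and uniform springs outside. This rule is local and commutes with isometries. Another centre or another nearby frame changes any quantity invariant under infinitesimal rigid motions only negligibly.

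\subsubsection*{The inductive statement}

A \textit{polymer} $\gamma$ is a finite set of cells, not necessarily connected. Let $n(\gamma)$ be the number of bad nodes in it. For the estimates only, fix a grid of cubes of side about $D/2$, so that each cube holds at most one cell centre. For a finite set $S$ of cubes put
\[
w_t(S)=\min_{\text{trees on }S}\ \prod_{\text{edges}}(td)^\sigma,
\]
where $d\ge1$ is the length of the edge in grid units. Put
\[
\|K\|_t=\sup_Q\sum_{S\ni Q}w_t(S)\,\sup e^{n(\gamma)\tau/\nu}|K(\gamma)| .
\]
The inner supremum is over nets, marks and polymers whose centres occupy $S$.

We use two standard tree summation bounds \cite{KP,BY}.
\begin{itemize}
\item[(T1)] Let $\|K\|_4\le\epsilon$. The sum of $\prod K(\gamma)$ over families of disjoint polymers in a set of cells equals $\exp\sum\phi(\Gamma)$, summed over the subsets $\Gamma$. Here $\phi(\Gamma)$ depends only on the polymers in $\Gamma$, and $\|\phi\|_2\le C\epsilon$. We apply this only in the absence of bad nodes.
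\item[(T2)] Enlarge sets by a bounded number of layers of cells, and merge those that intersect, multiplying the weights. For each $t$ there is $t_1$ such that a small norm $\|\cdot\|_{t_1}\le\eta$ before merging gives $\|\cdot\|_t\le C\eta$ afterwards. Families of two or more sets contribute at most $C\eta^2$.
\end{itemize}

The marks of level $0$ will be drawn from the particles, and those of level $k+1$ from those of level $k$, by probability kernels. Start with the unnormalized Gibbs weight on $\T$, and integrate out the particles and all nets and marks below level $k$. Let $W_k$ be the resulting density with respect to the law of the nets and the measure on marks. Its integral is $Z_\T$.

We say that level $k$ has the \textit{normal form} if, on all large tori,
\begin{equation}\label{form}
W_k=e^{-c_k|\T|}\exp\Big(-\int_{\T\setminus\cR}h\Big)\sum_{\{\gamma\}}\prod_\gamma K(\gamma),
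\end{equation}
where the sum is over families of disjoint polymers covering all bad nodes, and the following hold.
\begin{enumerate}
\item Where the marks are empty, $h$ is a constant $b_k$. Where they are crystals, $h=q+\Delta+v$ with
\begin{equation}\label{vb}
|v(z)|\le\epsilon\Big(1+\sum_{|x-z|\le D}\E_x\Big)^{3/2}.
\end{equation}
\item $\|K\|_4\le\epsilon$.
\item $v(z)$ and $K(\gamma)$ depend on the nets and marks within distance $2D^2$ of $z$ and of $\gamma$. As long as these sets are small compared with $\T$, they are given by rules that are independent of $\T$ and invariant under all isometries of $\R^3$. The data $c_k,b_k,\X_k,\C_k$ are independent of $\T$.
\end{enumerate}

\begin{proposition}\label{RG}
(a) There is an interval of rates $\lambda=\beta^{3/2}e^{\beta e_0+O(1)}$ on which level $0$ has the normal form and $b_0$ increases from $-2M_0$ to $2M_0$. The form $\C_0$ lies between two positive constants.

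(b) If level $k$ has the normal form and $|b_k|\le M_k$, then so has level $k+1$, and $|b_{k+1}|\le M_k^5$. The changes of $\X_k$ and $\C_k$ are at most $M_k^{-1}$.
\end{proposition}

The last assertion keeps all constants uniform in $k$. We prove (b) first. Levels $k$ and $k+1$ are called \textit{old} and \textit{new}, and their marks are $X$ and $Y$. Lengths are in old units, and $B$ denotes a new cell.

\subsubsection*{The block transformation}

An old node is \textit{clear} if no bad node is within distance $\nu$. Let $\tilde X_x$ be the mark of the clear node nearest to $x$. Let $\cD\supset\cR$ be the $2\nu$-neighbourhood of the old bad nodes.

\begin{lemma}\label{chain}
Suppose that $B(y,100M)$ contains at most $\nu$ bad nodes. Then any two clear nodes in $B(y,99M)$, at distance $r$, are joined by a chain of at most $C(r+\nu)$ good nodes with steps at most $5$. In $B(y,98M)$ the marks $\tilde X$ are all empty or all crystals. In the second case they have coordinates $\tilde u$ of size at most $CM^2\sqrt\tau$ in one frame, and $q(\tilde u)\le\nu^C\tau$.
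\end{lemma}

\begin{proof}
Translate the segment between the two nodes orthogonally by at most $\nu/2$. The translations that bring it within distance $5$ of a bad node have area at most $C\nu$, so some translate avoids them all. The nodes nearest to this translate and to the two connecting segments give the chain.

Along a chain of $j$ good nodes the type of the mark is constant, and the coordinates grow by at most $Cj^2\sqrt\tau$. By comparison of volumes, every node has a clear node within distance $\nu^2$. The remaining assertions follow.
\end{proof}

Given the old marks, the new ones are independent. Put $Y_y=*$ if $B(y,100M)$ contains more than $\nu$ bad nodes. Otherwise put $Y_y=\varnothing$ if $\tilde X$ is empty there. In the remaining case $Y_y$ is the crystal with new coordinates
\[
J'_y\theta^{\tilde u}+g_y,\qquad g_y\sim N(0,1+\Sigma_y),\quad\Sigma_y=J'_yGJ_y'^*=O(M^{-2}),
\]
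except that $Y_y=*$ if $|g_y|^2>\nu\tau$. Let $p_y$ be the density of this kernel.

The choice has the following meaning in the linear theory. Let $\theta$ be Gaussian with covariance $A^{-1}$, and obtain $u$ and $Y$ from $J\theta$ and $J'\theta$ by adding independent standard Gaussian vectors. The supports of different $J'_y$ are $M/2$ apart. So our kernel is the law of $Y$ given $u$, up to terms $e^{-cM}$. Let $\theta^*$ be the minimizer of level $k+1$ with data $Y$, for the moment with the old $\X_k$ and $\C_k$. The law of $u$ given $Y$ is that of
\begin{equation}\label{post}
J(\theta^*+\vartheta)+g,\qquad\vartheta\sim N(0,G'),\quad g\text{ standard}.
\end{equation}

Write the old density together with the kernel as a square:
\[
\tfrac12|\Lambda(u,Y)(z)|^2=q(z)+\tfrac12\sum_y\psi_M(z-y)\big|(1+\Sigma_y)^{-1/2}(J'_y\theta^u-Y_y)\big|^2 .
\]
Here $\Lambda$ is the vector of the linear functionals whose squares appear on the right. Let $X^*$ be the old marks with coordinates $u^*=J\theta^*$, and let $\zeta$ be the coordinates of $\tilde X$ relative to $X^*$. Put $\Lambda^*=\Lambda(u^*,Y)$ and $\Lambda\zeta=\Lambda(\zeta,0)$.

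If the new nodes within distance $MD$ of $z$ have $\E'_y\le t^2$, where $t\ge1$, then
\begin{equation}\label{smooth}
|\nabla^j\st\theta^*(z)|\le C_jtM^{-3/2-j},\qquad|\Lambda^*(z)|\le CtM^{-3/2}.
\end{equation}
The first bound is elliptic regularity in the new units. The second follows from \eqref{rho} below. Korn's inequality in $L^{3/2}$ and Sobolev's inequality give, for a ball $U$ of radius $5M$,
\begin{equation}\label{korn}
M^{-1}\|\zeta\|_{\ell^2(U)}\le CM^{-1/2}\|\Lambda\zeta\|_{L^{3/2}(2U)} .
\end{equation}
The components containing $J'$ control the rigid part of $\zeta$.

Under \eqref{post}, let $\mu_B$ and $\Sigma_B$ be the mean and covariance of $\zeta_B=(\zeta_x)_{x\in B}$ given the cells of smaller colours. This conditioning adds old springs in those cells. After localization $\mu_B$ depends only on the neighbours of $B$. Put
\[
\xi_B=\Sigma_B^{-1/2}(\zeta_B-\mu_B).
\]
The map $\zeta\mapsto\xi$ is triangular. As the number of colours is bounded, the map and its inverse have a range of boundedly many cells, and norm at most $M^C$. Cells of one colour are far apart. Hence
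\begin{equation}\label{white}
\sum_B|\xi_B|^2=\int|\Lambda\zeta|^2,\qquad\int\Lambda^*\cdot\Lambda\zeta=0,
\end{equation}
up to a quadratic and a linear form in $\zeta$ whose coefficients are local and negligible. The second identity is the equation for $u^*$.

\subsubsection*{The mean of the correction}

In \eqref{form} fix the polymers that contain bad nodes, and apply (T1) to the others. Call a set \textit{short} if its diameter is at most $M^a$ grid units, and \textit{long} otherwise. For every short $\Gamma$ without bad nodes, spread $-\phi(\Gamma)$ uniformly over $\Gamma$ and add it to $v$. Terms which meet a fixed polymer must be taken back. This gives a local factor $e^{O(\epsilon)}$ for each cell of such a polymer.

From now on $v$ includes these terms, also in the empty regions, and its original part is zero on $\cR$. It has range at most $r=M^{2a}$ and satisfies \eqref{vb} up to a constant.

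In an empty region let $\bar v$ be the mean of $v$ over the old nets. It is a constant. The next lemma treats the crystal, and it is where the invariance of the nets is used. Write $\st'=M^{3/2}\st$ for the strain in the new units, and let $\vartheta'\sim N(0,A^{-1}-G')$.

\begin{lemma}\label{taylor}
Let the new nodes near $B$ be good crystals. The mean of $\int_Bv$ over the old nets and over \eqref{post} is $\int_B\bar v$ up to a negligible error, where
\begin{equation}\label{tay}
M^3\bar v=a_0+a_1(\st'\theta^*)+\tfrac12a_2(\st'\theta^*,\st'\theta^*)-\tfrac12\Ex\,a_2(\st'\vartheta',\st'\vartheta')+v'.
\end{equation}
Here $a_0$ is a constant. The forms $a_1,a_2$ are attached to the frame and invariant under its point group. We have $|a_j|\le\epsilon M^{4-3j/2}$, and $v'$ is a local invariant density satisfying \eqref{vb} at level $k+1$.
\end{lemma}

\begin{proof}
Let $F(z,P,\theta)$ be the mean of $v(z)$ over the old nets and $g$, when the marks have coordinates $J\theta+g$ in the frame $P$. We count zero if some coordinate exceeds $\tau^2$. Put $\|\theta\|=\sup_{|x-z|\le r}|J_x\theta|$. Differentiating the density of $g$ shows that $F$ and its first three derivatives in $\theta$ are bounded by $C\epsilon r^C(1+\|\theta\|)^3$.

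Let $\bar F$ be the average of $F(z,P+s,\theta)$ over $s$ in a period cell of $P$. Such $s$ have length $O(1/L)$, and by invariance
\[
F(z,P+s,\theta)=F(z-s,P,\theta(\cdot+s)).
\]
So $\int_BF$ and $\int_B\bar F$ differ negligibly.

Up to negligible errors, adding a constant to $\theta$ translates $P$, which does not change $\bar F$. Adding an infinitesimal rotation turns $P$ by a negligible angle. By invariance this is the same as turning $\theta$ by that angle. We may therefore subtract from $\theta$ the rigid part of $J_z\theta$ in the definitions of $\bar F$ and $\|\theta\|$.

Let $\Theta=\vartheta+\vartheta'$, with independent summands. Its covariance $A^{-1}$ does not involve the new net. Let $p_0+p_1(\theta)+\frac12p_2(\theta,\theta)$ be the Taylor polynomial of $\Ex\bar F(\theta+\Theta)$ at $0$. The field $\vartheta'$ satisfies the first bound of \eqref{smooth} with $t=1$ in every moment. For uniform springs this follows by Fourier transform, and for the net from the resolvent identity.

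The second order Taylor remainder of $\theta\mapsto\Ex\bar F(\theta+\vartheta)$ is at most $C\epsilon r^C\|\theta\|^3$. For $\|\theta\|\le1$ this is the bound on the third derivative, and for $\|\theta\|\ge1$ it is the growth bound. Apply this at $\theta+\vartheta'$, average, and compare coefficients. We obtain
\[
\Ex\bar F(\theta^*+\vartheta)=p_0+p_1(\theta^*)+\tfrac12p_2(\theta^*,\theta^*)-\tfrac12\Ex p_2(\vartheta',\vartheta')+O(\epsilon r^Ct^3M^{-9/2}).
\]
We take the left side, localized, as $\bar v(z)$.

Expand $\theta^*$ and $\vartheta'$ about $z$, and keep their linear parts. This gives the terms $a_j$ of \eqref{tay}. The inversion in $z$ maps $P$ to a translate and reverses every homogeneous quadratic vector field. So $p_1$ vanishes on such fields. By \eqref{smooth},
\[
|v'|\le CM^3\epsilon r^C\big(tM^{-7/2}+t^2M^{-4}+t^3M^{-9/2}\big)\le\epsilon M^{-1/4}t^3,
\]
because $a$ is small. Finally $\epsilon M^{-1/4}\le2^{-E}\epsilon=\epsilon'$.
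\end{proof}

Put $\C_{k+1}=\C_k+a_2$. Obtain $\X_{k+1}$ from $\X_k$ by the strain $-\C_{k+1}^{-1}a_1$, measured in the new units. These data do not depend on $Y$. They define the new bad nodes, the set $\cR'$, and $h'=q'+\Delta'+v'$ in the crystal.

\subsubsection*{The Gaussian identity}

For two functions of the new cells write $F_B\sim\tilde F_B$ if
\[
F_B-\tilde F_B=\sum_{B'}j_{BB'}+O(\epsilon^{3/2}).
\]
The \textit{flux} $j_{BB'}=-j_{B'B}$ is to be a local invariant function of the nets and of $Y$. It must vanish unless the cells are neighbours, and satisfy $|j_{BB'}|\le\tau M^{-1/6}$.

\begin{lemma}\label{gauss}
There is a constant $c'=O(1)$ such that, for crystal cells at distance at least $MD'^2/2$ from the new bad nodes,
\begin{multline*}
\int_B\Big(\tfrac12|\Lambda^*|^2+\Delta+\bar v+\tfrac12\sum_y\psi_M(\cdot-y)\log\det(1+\Sigma_y)\Big)\\
\sim\int_B(c'+M^{-3}h')+\tfrac12\log\det\Sigma_B .
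\end{multline*}
\end{lemma}

\begin{proof}
We compute in one frame. All fluxes below involve only strains, residuals of springs and the nets. So they depend negligibly on the frame, and no global frame is needed. In the first two steps $q'$ and $\Delta'$ are taken with the old $\X_k,\C_k$.

\textit{The energies.} Put $f_y=Y_y-J'_y\theta^*$, so that $A\theta^*=\sum J_y'^*f_y$. Then
\begin{equation}\label{rho}
\theta^{u^*}=\theta^*-\varrho,\qquad\varrho=G\sum_yJ_y'^*f_y,\qquad|\varrho|+|\nabla\varrho|\le CtM^{-5/2}.
\end{equation}
Consequently $\frac12|\Lambda^*|^2-M^{-3}q'$ equals
\[
-\C(\st\theta^*,\st\varrho)+\tfrac12\Big(\C(\st\varrho,\st\varrho)+\sum_x\psi(\cdot-x)|J_x\varrho|^2\Big)+\tfrac12\sum_y\psi_M(\cdot-y)f_y\cdot\Sigma_yf_y .
\]
After integration by parts the three terms are equivalent to $-1$, $\frac12$ and $\frac12$ times $\sum_{y\in B}f_y\cdot\Sigma_yf_y$. They cancel, and the fluxes are $O(D^C\tau M^{-2})$.

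\textit{The determinants.} On spring measures consider the one-form $\frac12\int_B\tr(J_xG_\mm J_x^*)\,d\mm(dx)$. Its exterior derivative is
\[
-\tfrac12\int_{x\in B}\int_{x'}\|J_xG_\mm J_{x'}^*\|_{HS}^2\;d\mm(dx')\wedge d\mm(dx).
\]
The part with $x'\in B'$ is antisymmetric in $B,B'$. By Stokes' formula, the sum of the measures $\Delta$ along a polygonal path depends only on its endpoints, up to fluxes $O(M^C)$.

Go from uniform old springs to springs at all old and new nodes in two ways. The first path passes to the old nodes and then adds the new nodes. It gives $\Delta$ and the terms $\frac12\log\det(1+\Sigma_y)$. The second path passes to uniform new springs, then to the new nodes, and then adds the old nodes colour by colour. It gives a constant, $M^{-3}\Delta'$, and $\frac12\log\det\Sigma_B$. The constant is $O(1)$, and it is independent of the frame because $\psi$ is radial.

\textit{The new parameters.} A constant strain of the frame adds a linear field to the data and to $\theta^*$. Up to second order it adds $a_1(\st'\theta^*)$ to $q'$. The change of $\C$ adds $\frac12a_2(\st'\theta^*,\st'\theta^*)$, and a term from the variation of $\theta^*$. That term is a flux by the equation for $\theta^*$. The variation itself is a local function of $\st\theta^*$.

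Differentiate $\Delta'$ in the direction $a_2$, and move each term from the position of the spring to that of $a_2$. The integral over $s$ is then exact. It gives a constant minus $\frac12\Ex a_2(\st'\vartheta',\st'\vartheta')$. All second order terms are $O(\epsilon^2M^C\tau)$. Comparison with \eqref{tay} proves the lemma.
\end{proof}

In the empty regions put $h'=b_{k+1}=M^3(b_k+\bar v-c')$.

\subsubsection*{The large fields}

Let $\Phi$ be the density of the old exponent, with the enlarged $v$, plus $-\sum_y\psi_M(\cdot-y)\log p_y$. We may assume that all $p_y$ are positive. Then Lemma \ref{chain} applies near every good new node, and $\zeta$ is defined there. In empty regions we put $\zeta=0$ and $\Lambda^*=0$.

Let $s(z)$ be the distance to the new bad nodes in the new units, and let $\eta$ be a small constant. Put
\[
\chi=\min\big(1,e^{\eta(s-D'^2/3)}\big)\ \text{ if }s\ge D'^2/4,\qquad\chi=0\ \text{ otherwise}.
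\]
The jump of $\chi$ is negligible. Let $\cG$ be the set of new cells disjoint from $\cR'$, and $\zeta^\circ=\zeta1_\cG$. Define
\begin{multline}\label{Psi}
\Psi_B=\int_B\Big(\Phi-c'-M^{-3}h'1_{\T\setminus\cR'}\Big)-\int_B\Lambda^*\cdot\Lambda(\chi\zeta)\\
+\tfrac12|\xi_B(\zeta^\circ)|^2-\tfrac12\int_B|\Lambda\zeta^\circ|^2-\sum_{B'}j_{BB'} ,
\end{multline}
where $j$ is the flux of Lemma \ref{gauss} between cells of $\cG$. By \eqref{white} we can add negligible local terms so that everything after the first integral sums to exactly zero over the torus. It remains to integrate $e^{-\sum\Psi_B}$ and the remaining old polymers.

A new cell is \textit{wild} in each of the following cases.
\begin{itemize}
\item It is not in $\cG$.
\item $Y$ is empty there and some old mark in the cell is not.
\item $Y$ is a crystal there, and either some old mark in the cell or its neighbours has no coordinates of size at most $\tau$ relative to $X^*$, or the vector $\xi_B$ computed from these coordinates has $|\xi_B|>\tau^{1/4}$.
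\end{itemize}
Fix a large constant $C_1$. If no wild cell is within $C_1$ steps of $B$, these coordinates are at most $M^C\tau^{1/4}$ near $B$. By \eqref{smooth} no old node there is bad, $\tilde X=X$, and the cutoff on $g_y$ is inactive. Lemma \ref{gauss} then gives
\begin{equation}\label{tame}
\Psi_B=\tfrac12|\xi_B|^2+\tfrac12\log\det\Sigma_B+\int_B(v-\bar v)+O(\epsilon^{3/2}).
\end{equation}
The first two terms are absent in an empty region. Let $\Omega$ and $\Omega^-$ be the sets of cells within $3C_1$ and $2C_1$ steps of a wild cell.

\begin{lemma}\label{large}
Let $O$ be a component of $\Omega$ with $|O|$ cells, $n_1$ old bad nodes and $n_2$ new bad nodes. Then
\[
\sum_{B\in O}\Psi_B+n_1\tau/\nu\ \ge\ n_2\tau'/\nu'+\tau^{1/3}|O| .
\]
\end{lemma}

\begin{proof}
Call an error \textit{admissible} if it is at most $M^C|O|+\tau M^{-1/7}(n_1+n_2)$. The terms $b_k$, $b_{k+1}$, $c'$, $v$, $\Delta$ and the determinants are admissible. So are the fluxes missing at the boundary of $\cG$, since at most $D^Cn_2$ cells are affected.

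\textit{The quadratic terms.} Take the field whose $\xi$ equals $\xi(\zeta^\circ)$ on $O$ and zero elsewhere. It agrees with $\zeta^\circ$ near $O\cap\Omega^-$. By \eqref{white},
\[
\sum_{B\in O}|\xi_B(\zeta^\circ)|^2\ge\int_{O\cap\Omega^-}|\Lambda\zeta^\circ|^2-|O|.
\]
So the two quadratic terms in \eqref{Psi} remove at most $\frac12\int_{O\setminus\Omega^-}|\Lambda\zeta|^2$.

\textit{The region $\chi>0$.} Outside $\cD$ the main part of $\Phi$ is $\frac12|\Lambda^*+\Lambda\zeta|^2$, and
\[
\tfrac12|\Lambda^*+\Lambda\zeta|^2-\chi\Lambda^*\cdot\Lambda\zeta\ge\tfrac12\chi\big(|\Lambda^*|^2+|\Lambda\zeta|^2\big).
\]
On $\cD$ the main part of $\Phi$ is nonnegative, and $|\Lambda\zeta|\le\nu^C\sqrt\tau$ by Lemma \ref{chain}. By \eqref{smooth} the integrals of $|\Lambda^*|^2$ and $|\Lambda^*||\Lambda\zeta|$ over $\cD$ are at most $\nu^C\tau M^{-3/2}n_1$. This is admissible.

We must also replace $\chi\Lambda\zeta$ by $\Lambda(\chi\zeta)$. Take a ball of radius $M$ on which $\chi$ is comparable to $\bar\chi$, and let $U$ be the concentric ball of radius $5M$. The $L^2$ norm of the difference is at most $C\eta\bar\chi M^{-1}\|\zeta\|_{\ell^2(U)}$. By \eqref{korn} and H\"older's inequality this is at most
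\[
C\eta\bar\chi\Big(\|\Lambda\zeta\|_{L^2(2U\setminus\cD)}+\nu^C(\tau/M)^{1/2}1_{\{2U\cap\cD\ne\emptyset\}}\Big).
\]
For small $\eta$ the resulting error is absorbed by $\frac14\chi(|\Lambda^*|^2+|\Lambda\zeta|^2)$ and an admissible term. This is needed only where $s<D'^2/2$. On cells that meet $\T\setminus\cR'$ all of $\frac12|\Lambda^*|^2$ is left, and it cancels $h'$ by Lemma \ref{gauss}.

We have shown that, up to an admissible error,
\begin{equation}\label{gain}
\sum_{B\in O}\Psi_B\ge\tfrac14\int_{(O\cap\Omega^-)\setminus\cD}\chi|\Lambda\zeta|^2+\int_{O\cap\{s\le100\}}\Phi^+ ,
\end{equation}
where $\Phi^+=q1_{\T\setminus\cD}+c\sum_y\psi_M(\cdot-y)\min(|g_y|^2,\nu\tau)$. The sum is over those $y$ at which $g_y$ was drawn.

\textit{A new bad node $y$.} Consider the new nodes $y'$ within distance $10M$ of $y$. If one has the mark $*$, then there are $\nu$ old bad nodes nearby, whose penalty is $\tau$, or else $|g_{y'}|^2>\nu\tau$. If none has the mark $*$, all are crystals by Lemma \ref{chain}. Korn's inequality in $L^{3/2}$ then gives
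\[
(\E'_y)^{1/2}\le C\Big(\int_{B(y,20M)\setminus\cD}q\Big)^{1/2}+\nu^C(\tau/M)^{1/2}+C\sum_{y'}|g_{y'}| .
\]
Since $\E'_y>\tau'$, in every case we gain $c\tau$ from \eqref{gain} or from $n_1\tau/\nu$. Each gain is shared by boundedly many $y$, and $c\tau\gg\tau'/\nu'+D^C\tau^{1/3}$.

\textit{The other wild cells.} A wild cell outside $\cG$ is paid for by a new bad node. A wild cell with an old bad node within three steps is paid for by that node, as $\tau/\nu\gg\tau M^{-1/7}$. Any other wild cell lies in a crystal region, and $\|\zeta\|\ge M^{-C}\tau^{1/4}$ on it and its neighbours. By \eqref{korn} it gains $M^{-C}\tau^{1/2}$ in \eqref{gain}. For large $T$ this is much larger than $\tau^{1/3}+M^C$.
\end{proof}

\subsubsection*{The new polymers}

Sum over the set of wild cells. In $\Omega$ keep the old marks as variables. Outside $\Omega$ pass to $\xi_B$. The Jacobian is triangular, so \eqref{tame} gives
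\[
e^{-\Psi_B}dX_B=(1+f_B)\,\gamma_B(d\xi_B),
\]
where $\gamma_B$ is the standard Gaussian law conditioned on $|\xi_B|\le\tau^{1/4}$. For large $E$ we have $|f_B|\le M^C\tau^{3/2}\epsilon\le\epsilon^{0.9}$.

Far from $\Omega$ the law of the old marks near $B$ is negligibly close to \eqref{post} in total variation. Indeed the dimension is at most $M^C$, the covariance is bounded below, and all changes of coordinates are negligible in $C^1$. Hence Lemma \ref{taylor} gives
\begin{equation}\label{mean}
|\Ex f_B|\le C\epsilon^{3/2}.
\end{equation}

Next we make the old nets local. Let $A_B$ be the event that they are not finished in $B$ at time $\sqrt M$. Sum over the set of cells where $A_B$ occurs, and accept later points only in those cells. In the other cells expand the indicator $1-1_{A_B}$. Put each remaining factor equal to zero if the net it needs is then incomplete; this changes only terms that cancel. The events $A_B$ have a finite range of dependence, so any $j$ of them occur with probability at most $e^{-cj\sqrt M}$.

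Expand $\prod(1+f_B)$ and $\prod_{\Gamma\text{ long}}(1+(e^{\phi(\Gamma)}-1))$. Each term is a product of objects of four kinds.
\begin{enumerate}
\item Components $O$, with their short old polymers. We give them the penalties of all their old bad nodes. The marks in $O$ have total mass at most $e^{M^C|O|}$. By Lemma \ref{large} the weight is at most $\exp(-n_2\tau'/\nu'-\frac12\tau^{1/3}|O|)$.
\item Cells with a factor $\pm1_{A_B}$.
\item Cells with a factor $f_B$.
\item Long old polymers with bad nodes, and long sets $\Gamma$.
\end{enumerate}
Enlarge each object by a bounded number of layers of cells, so that it contains all integration variables on which it depends. Merge those that intersect. The constraints of disjointness and covering act within the merged sets, and different merged sets use independent variables. So the integral factorizes. This defines $K'$ and gives \eqref{form} at level $k+1$. Every rule used is local and invariant.

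It remains to bound $K'$. Let a long old set $S$ meet a set $S'$ of $j$ new grid cubes, and let $d_i$ be the edges of its optimal tree. Then
\[
w_2(S)=\prod_i\big(2\min(d_i,M)\big)^\sigma\prod_i\max(1,d_i/M)^\sigma .
\]
The image of the tree connects $S'$, so the second product is at least $(Ct)^{-\sigma j}w_t(S')$. The sum $\sum\min(d_i,M)$ is at least $M^a$, and also at least $c(j-C)M$. Hence the first product is at least $M^{ca\sigma j}$. For large $\sigma$ and any fixed $t$ we get $w_2(S)\ge M^{10j}w_t(S')$.

A new cube contains at most $CM^3$ old ones. So the objects of the fourth kind have new norm $O(\epsilon M^{-7})$. Those of the first two kinds are negligible. A single $f_B$ is bounded by \eqref{mean}, and by (T2) larger families contribute $O(\epsilon^{1.8})$. Thus $\|K'\|_t\le\epsilon/M\le\epsilon'$ for any fixed $t$. This proves Proposition \ref{RG}(b).

\subsubsection*{The first step}

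For (a) we run the same argument with the particles as the old variables. Take $L=1$, $M=L_0=\beta^{1/N}$, $\epsilon=M^{-E}$, and temporarily $\tau'=\tau=M^T$ and $\nu'=\nu$. The new nets are those of level $0$. Put
\[
R=M^{1/100},\qquad\X_0=\X_R,\qquad\lambda=\beta^{3/2}e^{\beta e_R+\mu},\quad|\mu|\le C.
\]
Displacements are measured in units of $\beta^{-1/2}$, which absorbs the factor $\beta^{3/2}$. We list what changes.

\textit{The kernel.} A particle is bad if $\beta d_x^2>\tau$. By (P1) it costs $c\tau$. Put $Y_y=*$ if $B(y,100M)$ contains a bad particle, and $Y_y=\varnothing$ if it contains no particle. Otherwise, chaining the local matchings shows that the particles in $B(y,99M)$ are a frame displaced by some $u$ with $|u|\le CM^2\sqrt\tau$. Then $Y_y=J'_yu+g_y$, with the same cutoff as before. Here $g_y$ is standard and the affine approximation is taken over the sites. The set $\cD$ is not needed.

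\textit{The linear theory.} By (P2), $\beta H_x=Q_x(u)$ up to a negligible error. We spread this term with $\psi$ and use it in place of $q$ in $\Lambda$. By (P1), $Q_x\ge c[u]_x^2$. Interpolating $u$, we obtain \eqref{korn} with $\|\Lambda\zeta\|_{L^2}$ on the right, and exponential decay on the length $M$. The upper bound in (P2) gives the estimate for $\chi\Lambda\zeta-\Lambda(\chi\zeta)$.

Now $u^*$ is the minimizer on the sites. Its local versions, joined by a partition of unity, define a point set $X^*$. A point of space is assigned to the cell of the nearest point of $X^*$. In a crystal cell that is not wild, each point of $X^*$ carries exactly one particle, with displacement $\zeta$. Cells of $\Omega$ contribute at most $e^{M^C}$ each to the integral over particles, by the term $m_x$ in (P1).

\textit{The energies.} Let $\frac12\C_0(e,e)$ be the minimum, over periodic corrections of the linear field $ex$, of the mean of $Q_x$ per unit volume. It lies between $c|e|^2$ and $C|e|^2$. Let $\theta^*$ be the continuum minimizer, and let $\hat u$ be $\theta^*$ plus the optimal correction for the local value of $\st\theta^*$.

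Pair $\Lambda(\hat u,Y)$ with $\Lambda\zeta$ and freeze the strain. By the equation for the correction, the elastic part is $\C_0(\st\theta^*,\st\zeta)$ up to differences of terms linear in $\nabla\zeta$. Summation by parts moves these differences to $\st\theta^*$, and gains $M^{-1}$ by \eqref{smooth}. The main part cancels by the equation for $\theta^*$. Coercivity and exponential decay now give
\begin{equation}\label{hom}
\|\Lambda(u^*-\hat u)\|_{L^2(B(z,M))}\le Ct/M .
\end{equation}
Convolve $\frac12|\Lambda^*|^2$ with $\psi_{M^{3/4}}$. This is a flux $O(D^C\tau M^{-1/4})$. By \eqref{hom} and \eqref{smooth} the result is $M^{-3}(q'+O(t^2M^{-1/4}))$.

\textit{The determinants.} Let $\mathcal Q$ be the matrix of $\int|\Lambda\zeta|^2$. For $s\ge0$ let $\zeta=S\xi$ be the triangular substitution for $\mathcal Q+s$, so that $SS^*=(\mathcal Q+s)^{-1}$. Then
\[
\partial_s\log\det\Sigma_B=-\tr(S^*S)_{BB}\sim-\tr(SS^*)_{BB}.
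\]
Integrating over $s$ gives $-\log\det\Sigma_B\sim\tr(\log\mathcal Q)_{BB}$. Move the new springs to the uniform ones, with matrix $\bar{\mathcal Q}$. By cyclicity of the trace, $\frac12\tr(\log\mathcal Q)_{BB}$ is equivalent to $\frac12\tr(\log\bar{\mathcal Q})_{BB}$ plus the lattice analogue of $\Delta'$. The argument for \eqref{hom} shows that this analogue is $\Delta'+O(1/M)$ in the new units.

The diagonal of $\log\bar{\mathcal Q}$ is periodic. It is bounded, since the logarithm of the squared wave number is integrable. After convolution with $\psi_M$, it and the constants per particle give $c'=-\rho\mu+O(1)$ up to a negligible error. Here $\rho$ is the density of $\X_0$, and the term $O(1)$ is independent of $\mu$. So Lemma \ref{gauss} holds with
\begin{equation}\label{v0}
|v'|\le M^{-1/5}\Big(1+\sum\E'_y\Big),\qquad b_0=-M^3c' ,
\end{equation}
with the sum as in \eqref{vb}. We restrict $\mu$ to the interval where $|b_0|\le2M_0$.

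\textit{The tail.} The potential left out of $H^R$ supplies the objects of the fourth kind. Let two cells, at distance $d$ in grid units, contain $N_1$ and $N_2$ particles. For large $\alpha_0$ their Mayer factor is at most $\delta e^{\delta(N_1^2+N_2^2)}$, where $\delta=\beta^{-5}(1+d)^{-\sigma-4}$. In a cell $N_1^2\le M^4\sum(1+m_x)$. So the exponentials are harmless outside $\Omega$, and are absorbed by (P1) inside it.

\textit{The threshold.} We now have \eqref{form} with the threshold $\tau=M^T$, and we lower it to $\tau_0=M_0^T$. The set $\cR$ grows. We move the factor $e^{-\int h}$ of the added part into the polymers.

By \eqref{qE} and \eqref{v0}, an added bad node gains $c\tau_0$, unless it lies within distance $3D^2$ of an earlier bad node. In that case it is paid for by the penalty $\tau/\nu$ of the earlier node, which also covers the nearby errors $D^CM^{-1/5}\tau$. The other losses are at most $D^CM_0$ per bad node. By (T2) we obtain $\|K\|_4\le\epsilon_0$. Since $M^{-1/5}\le\epsilon_0$, \eqref{v0} implies \eqref{vb}. Proposition \ref{RG} is proved. \qed

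\subsubsection*{The coexistence}

Let level $k$ have the normal form with $|b_k|\le M^5$, and let $V=|\T|L^{-3}$. We omit the common factor $e^{-c_k|\T|}$. In the crystal $h\ge-C$. Hence, for a configuration with $n_1$ bad nodes and empty volume $V_0$ outside $\cR$,
\begin{equation}\label{up}
W_k\le\exp\big(CV-b_kV_0-n_1\tau/\nu\big).
\end{equation}
The marks have total mass at most $e^{CDV}$, and $|\cR|\le CD^6n_1$.

Let $\mathcal A^g_k$ be the event that all marks are empty. Choose a crystal $P$ that is periodic on $\T$ and tends to $\X_k$ as $\T$ grows. Let $\mathcal A^c_k$ be the event that all marks have coordinates at most $1$ relative to one translate of $P$. Neither event has bad nodes, so (T1) gives
\begin{equation}\label{low}
\int_{\mathcal A^g_k}W_k\ge e^{-(b_k+1)V},\qquad\int_{\mathcal A^c_k}W_k\ge e^{-CV}.
\end{equation}

We now relate marks to particles. If a mark of level $j+1$ is not $*$, all but $C\nu_j^4$ nodes of level $j$ near it are clear and have its type. If it is a crystal, their marks differ from it there by at most $L_j^{-1/3}$ in the original units.

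Call a point \textit{faithful from level $j$} if its nearest nodes of levels $j,\dots,k-1$ are clear. Among points whose nearest mark of level $k$ is not $*$, the others fill at most a fraction
\begin{equation}\label{frac}
\sum_{i\ge j}C\nu_i^4M_i^{-3}\le M_j^{-1}
\end{equation}
of the torus. Near a point faithful from level $0$, the configuration is empty or is within $o(1)$ of the mark of level $k$. Here and below $o(1)$ refers to $\beta\to\infty$, uniformly in $k$.

Particles with $m_x=0$ have bounded density. By (P1) and $Z_\T\ge1$, we have $\sum m_x\le\beta^{-1/2}|\T|$ except with probability $e^{-|\T|}$, and this sum has an exponential tail. So the exceptional volume contributes $o(1)$ to the density.

For $\lambda$ in the interval of Proposition \ref{RG}(a), apply (b) as long as $|b_k|\le M_k$. There are three cases.

Suppose that we stop with $b_k>M_k$. By \eqref{up} and \eqref{low}, the crystal marks fill all but a fraction $M_k^{-1/2}$ of the torus, except with probability exponentially small in $|\T|$. An exponential bound survives a small change of $\lambda$. Hence both $\rho^\pm(\lambda)$ equal $\rho_0+o(1)$.

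Suppose that we stop with $b_k<-M_k$. In the same way both $\rho^\pm(\lambda)$ are $o(1)$.

Suppose that we never stop. Then both events in \eqref{low} have probability at least $\exp(-CM_kL_k^{-3}|\T|)$, and $M_kL_k^{-3}\to0$. Hence $\rho^-(\lambda)=o(1)$ and $\rho^+(\lambda)\ge\rho_0-o(1)$.

The left end of the interval is in the second case, and the right end is in the first. By convexity there is $\lambda_*$ between them with $\rho^-(\lambda_*)\le\rho_0/2\le\rho^+(\lambda_*)$. It must be in the third case. Comparison with the right end gives $\rho^+(\lambda_*)=\rho_0+o(1)$.

At $\lambda_*$ condition on $\mathcal A^g_k$ or on $\mathcal A^c_k$. Let $k\to\infty$, with $\T$ growing fast enough. The laws of the particles are translation invariant and have relative entropy $o(|\T|)$. Their limits are Gibbs measures $P^g$ and $P^c$ with the stated densities.

Choose a nonzero vector in the dual lattice of $\X$ at which the structure factor does not vanish. Let $\mathbf k$ be the corresponding vector for $P$, and $s$ the translation in $\mathcal A^c_k$. By \eqref{frac}, $|\T|^{-1}\sum e^{i\mathbf k\cdot(x-s)}$ is within $o(1)$ of a fixed nonzero number in mean. Translation invariance gives \eqref{bragg} on the torus. The vectors $\mathbf k$ converge, because the $\X_k$ do. So \eqref{bragg} passes to the limit.

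By the mean ergodic theorem, $r^{-3}\sum_{|x|\le r}e^{i\mathbf k\cdot x}$ converges under $P^c$ to a tail variable which is not identically zero. A translation by $s$ multiplies it by $e^{i\mathbf k\cdot s}$. Conditioning it to have positive real part gives a Gibbs measure that is not translation invariant. The spectral measure of $P^c$ is locally finite and has an atom at $\mathbf k\ne0$, so it is not rotation invariant.

\subsubsection*{The clusters}

Suppose that an $\ell$-cluster passes within distance $1$ of a point $z$ and has diameter at least $L_j$, in the original units. We claim that the nearest mark of level $j$ is not empty. For $j=0$ this is immediate. A cluster of diameter $L_{j+1}$ passes, by induction, at least $cM_j$ nonempty nodes of level $j$ within distance $L_{j+1}$ of $z$. An empty mark of level $j+1$ allows only $C\nu_j^4$. This proves the claim.

By \eqref{frac}, under $P^g$ such a cluster passes near the origin with probability at most $M_j^{-1}$. So all clusters are finite.

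To every crystal node we attach a cluster, in such a way that crystal nodes of level $j$ within distance $10L_j$ have the same one. At level $0$ the particles within distance $20L_0$ of the node lie in one cluster, because $\ell>\ell_0$. At level $j+1$ the clear nodes of level $j$ nearby share a cluster, by the chains of Lemma \ref{chain}. Neighbouring new nodes have clear nodes in common.

The cluster of a node of level $k$ has diameter at least $L_k$. On $\mathcal A^c_k$ it contains the particles near each point of the node's Voronoi cell that is faithful from level $0$. Now \eqref{frac} gives the last assertion of Theorem \ref{main}. \qed

\subsection{The proof of the ground state condition}

We use two geometric facts. The kissing number in $\R^3$ is twelve. A packing of equal balls in which every ball touches twelve others consists of hexagonal layers \cite{Ha}; we call it a Barlow packing. As in \cite{Th,FT}, we express long distances through the lengths of nearest neighbour bonds.

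In this subsection $\varphi$ includes the cutoff at $R$, and $o(1)$ refers to $n\to\infty$, uniformly in large $R$.

In a Barlow packing with bonds of length $1$, each point has twelve neighbours at distance $1$, six at $\sqrt2$, and at most two at $\sqrt{8/3}$. All other distances are at least $\sqrt3$. The hexagonal close packing (hcp) is the one in which every point has two neighbours at $\sqrt{8/3}$. Put
\[
\gamma=w\big(\sqrt{8/3}\big),\qquad\varepsilon=n^3w(1.4).
\]
For both choices of $w$ we have $\varepsilon^2=o(\gamma)$ and $w(\sqrt3)=o(\gamma)$.

The symmetries of hcp are transitive on points and have two orbits on bonds. Minimize the energy per particle over the two bond lengths near $1$. This defines $\X_R$ and $e_R$. The optimal lengths are $1+O(\varepsilon)$, and $\varphi'=O(\varepsilon)$ there. The energy is strictly convex near them, so they converge as $R\to\infty$. We take $r_0=\frac12$ and $R_0=20$.

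\subsubsection*{The local cost}

Assume first that all $m_x$ vanish. A \textit{bond} is a pair at distance between $1-\eta$ and $1+\eta$. A particle is \textit{tight} if it has twelve bonds and no closer particle. By compactness and the two facts above, we can fix a small $\eta$ and a large $R_1$, independent of $n$, with two properties.
\begin{itemize}
\item A particle has at most twelve bonds if no pair near it is closer than $1-\eta$.
\item If all particles in $B(x,R_1)$ are tight, then in $B(x,100)$ the configuration is as close as we have prescribed to a Barlow packing.
\end{itemize}
In the second case call $x$ \textit{hexagonal} if this piece is hcp, and \textit{faulted} if $x$ has fewer than two neighbours at distance about $\sqrt{8/3}$. Within a fixed distance of a particle that is not hexagonal there is one that is faulted or not tight.

For a bond $b$ let $\delta_b$ be its length minus the corresponding length in $\X_R$, if both ends are hexagonal, and its length minus $1$ otherwise. Put
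\[
s_x=\begin{cases}n&\text{if some particle is closer to $x$ than }1-\eta,\\
1&\text{if $x$ is otherwise not tight},\\
\gamma1_{\{x\text{ faulted}\}}+\sum_{b\ni x}\delta_b^2&\text{if $x$ is tight},\end{cases}
\]
and $S_x=\sum_{|y-x|\le CR}(1+|x-y|)^{-10}s_y$.

\begin{lemma}\label{local}
There is a local invariant decomposition $H^R-e_R\#\omega=\sum_xH^0_x$ with $H_x^0\ge cs_x-o(1)S_x$, where $c$ is independent of $n$ and $R$.
\end{lemma}

\begin{proof}
Split $\varphi=\varphi_0+\sum_{j\ge4}\varphi_j$ smoothly, with $\varphi_0$ supported in $r\le16$ and $\varphi_j$ in $2^{j-1}\le r\le2^{j+1}$. Let $E_{xj}$ be $\frac12\sum_y\varphi_j(|x-y|)$ minus its value in $\X_R$. Call $x$ \textit{$0$-perfect} if it is hexagonal. For $j\ge4$ call it \textit{$j$-perfect} if all particles within distance $2^{j+3}$ are hexagonal and their bonds have $|\delta_b|\le2^{-10j}$.

The tetrahedra and octahedra of a Barlow packing are infinitesimally rigid and tile space face to face. So near such a packing the distances are smooth functions of the bond lengths. For a distance of order $2^j$ we compose $O(2^j)$ motions close to the identity. Three derivatives are then bounded by $2^{Cj}$.

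For a $j$-perfect $x$, Taylor's formula therefore gives
\begin{equation}\label{exp}
E_{xj}=\sum_ba_{xjb}\delta_b+O\Big(\varepsilon_j\sum_b\delta_b^2\Big)+\tfrac121_{\{j=0\}}\sum_{b\ni x}V_b .
\end{equation}
The first two sums are over nearby bonds. Here $\varepsilon_0=\varepsilon$, $\varepsilon_j=2^{-jn/2}$ for $j\ge4$, and $|a_{xjb}|\le C\varepsilon_j$. The term $V_b$ is the value of $\varphi$ on $b$ minus its tangent at the reference length, and $V_b\ge c\delta_b^2$. For $j=0$ we use this formula only when all particles within distance $100$ are hexagonal, and we add that requirement to the definition of $0$-perfect.

By averaging we choose the coefficients invariant under the symmetries of $\X_R$. In $\X_R$ the sum $\sum_{x,j}a_{xjb}$ is then constant on each orbit of bonds. It is proportional to the derivative of the energy per particle with respect to that bond length. Hence
\begin{equation}\label{null}
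\sum_{x,j}a_{xjb}=0 .
\end{equation}
Define $H^0$ by starting from $\sum_jE_{xj}$ and letting each $j$-perfect $x$ pass $a_{xjb}\delta_b$ to the two ends of $b$ in equal parts.

Let $j\ge4$, and suppose that a particle within distance $C2^j$ of $x$ is not $j$-perfect. Then $S_x\ge c\gamma2^{-30j}$. All terms of index $j$ at $x$, including missing transfers, are at most $2^{Cj}\varepsilon_j=o(1)2^{-j}S_x$. There remain three cases, distinguished within a large fixed distance of $x$.

If all particles there are hexagonal, \eqref{exp} and \eqref{null} give the claim.

Suppose that all are tight, but one is not hexagonal. Then $S_x\ge c\gamma$. Compare the neighbourhood of $x$ with its Barlow packing, and use that $e_R$ is at most the energy of the unstrained hcp. We obtain
\[
H^0_x\ge c\sum_{b\ni x}\delta_b^2+\gamma1_{\{x\text{ faulted}\}}-C\varepsilon\sum_{b\text{ near }x}|\delta_b|-o(\gamma).
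\]
Since $\varepsilon^2=o(\gamma)$, we have $\varepsilon|\delta_b|\le o(1)(\delta_b^2+\gamma)$. The claim follows.

Suppose that some particle there is not tight. Then $S_x\ge c$. The transfers and the pairs beyond distance $1+\eta$ contribute $o(1)$, and $e_R=-6+o(1)$. If $x$ is tight, $H_x^0\ge cs_x-o(1)$. If $s_x=n$, then $H^0_x\ge\frac12\varphi(1-\eta)-C\ge n$. If $s_x=1$, then either $x$ has at most eleven bonds and $H_x^0\ge\frac12-o(1)$, or $S_x\ge cn$ and the bound $H_x^0\ge-C$ suffices.
\end{proof}

\subsubsection*{The end of the proof}

Let each $y$ pass $c_1(1+|x-y|)^{-10}s_y$ to each $x$, with a smooth cutoff at a distance of order $R$. For small $c_1$ it gives away at most $cs_y/2$. For large $n$ the result satisfies $H_x\ge c_1S_x/2$. Now fix $n$. If all particles near $x$ are hexagonal, rigidity gives $d_x^2\le CS_x$. Otherwise $S_x\ge c\gamma$. This is (P1).

For $\|u\|_\infty\le R^{-\kappa}$, with $\kappa$ a large absolute number, all particles concerned are perfect at all scales. Then $H_x$ is smooth, with third derivatives at most $CR^C$. By \eqref{exp} and \eqref{null} it vanishes to second order, and its quadratic part has the bound in (P2).

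Finally let $\omega$ be arbitrary, and call $x$ \textit{crowded} if $m_x\ge1$. Apply the above to the uncrowded particles. Assign the energy of a pair with exactly one crowded member to that member. For two crowded particles, share the energy equally if it is positive or their values of $m$ agree. Otherwise assign it to the one with the larger $m$.

A ball of diameter $\frac12$ contains at most $m_x+1$ particles $y$ with $m_y\le m_x$. So a crowded $x$ receives at least $(\frac12\varphi(\frac12)-C)m_x$, with $C$ independent of $n$. It can pass one unit to each of the boundedly many uncrowded particles within distance $2R_0$, and still keep $2m_x$. This gives (P1) for all configurations and does not affect (P2). Theorem \ref{ground} is proved. \qed

\end{document}
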